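\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\esup}{\operatorname*{ess\,sup}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\centerline{\bf \large THE LIMIT OF THE K\"AHLER-RICCI FLOW}
\smallskip
\centerline{\bf \large ON A FANO FIBRATION}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider a K\"ahler-Ricci flow which collapses a Fano fibration in finite time, with no
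restriction on the fibers or on the singularities of the base. We prove that the limiting
current on the base has Monge-Amp\`ere density in $L^p$ for some $p>1$, as conjectured by Song
and Tian. We also show that the Gromov-Hausdorff limit is Ahlfors regular and rectifiable, of
the same dimension as the base.
\end{abstract}

\section{Introduction}

Let $(X,\omega_0)$ be a compact K\"ahler manifold of complex dimension $n$, and let
$\omega=\omega(t)$ solve the K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\partial}{\partial t}\omega=-\Ric(\omega),\qquad \omega(0)=\omega_0 .
\end{equation}
Suppose that the maximal existence time $T$ is finite, and that the flow collapses along a
fibration in the sense that
\begin{equation}\label{class}
[\omega_0]-T[\Ric(\omega_0)]=[\pi^*\omega_Y].
\end{equation}
Here $\pi:X\to Y$ is a surjective holomorphic map with connected fibers, and $(Y,\omega_Y)$ is a
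normal compact K\"ahler space of dimension $m$, with $0<m<n$. The general fiber is then a Fano
manifold. We allow $\pi$ to have singular fibers and fibers of larger dimension, and we assume
nothing about the stability of the fibers. If $[\omega_0]/2\pi$ is rational, the base point free
theorem provides such a map whenever the volume tends to zero and the limiting class is nonzero.

Jian and Song \cite{JS1} recently proved that the scalar curvature is $O((T-t)^{-1})$. It follows
that $\omega(t)$ converges weakly to $\pi^*\omega_T$, where $\omega_T$ is a closed positive current
on $Y$ with continuous local potentials. They also showed \cite{JS2} that $(X,\omega(t))$ converges
in the Gromov-Hausdorff sense to $(Y,d_T)$, for a distance $d_T$ inducing the topology of $Y$. Our
main result describes these limits. We write $B(y,r)$ for the balls of $d_T$.

\begin{theorem}\label{main}
Assume \eqref{class}. Then there are constants $p>1$ and $C$ such that the following hold.
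\begin{enumerate}
\item[(a)] $\omega_T^m=F\,\omega_Y^m$ with $F\in L^p(Y,\omega_Y^m)$. On the smooth locus of $Y$ we have
$C^{-1}\omega_Y\le\omega_T\le CF\,\omega_Y$.
\item[(b)] For every $y\in Y$ and $0<r\le\operatorname{diam}(Y,d_T)$,
\[ C^{-1}r^{2m}\le\int_{B(y,r)}\omega_T^m\le Cr^{2m}. \]
The space $(Y,d_T)$ has Hausdorff dimension $2m$ and is countably $2m$-rectifiable. The measures
$(T-t)^{m-n}\pi_*(\omega(t)^n)$ converge weakly to a positive multiple of $\omega_T^m$.
\end{enumerate}
\end{theorem}

Part (a) answers a question from the analytic minimal model program of Song and Tian \cite{ST}. For
a projective variety $Y$ with log terminal singularities and an ample $\mathbb{Q}$-divisor $H$, they
introduced the class $\mathcal{K}_{H,p}(Y)$ of closed positive currents in $c_1(H)$ with bounded local
potentials and $L^p$ Monge-Amp\`ere density. They ran the flow from any such current, and proved
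that divisorial contractions and flips preserve the union of these classes over $p>1$. They
conjectured \cite[Section 6.2]{ST} that the limit of the flow on a Mori fiber space is again of this
kind, so that their procedure starts over on the base. We obtain this for every smooth $X$.

\begin{corollary}\label{cor}
Suppose in addition that $[\omega_0]/2\pi$ is rational and that $Y$ is $\mathbb{Q}$-factorial with log
terminal singularities, as is the case when $\pi$ contracts an extremal ray. Write
$[\omega_Y]=2\pi c_1(H)$. Then $\omega_T/2\pi\in\mathcal{K}_{H,p}(Y)$ for some $p>1$. In particular
the flow continues on $Y$ as the unique weak K\"ahler-Ricci flow of \cite{ST} starting at $\omega_T$.
\end{corollary}

(Flows with rougher initial data were constructed later in \cite{GLZ}. The new point in the
corollary is the regularity of $\omega_T$.) To prove Theorem \ref{main} we establish two estimates
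which hold at every point $y\in Y$ and every small scale $r$ (Proposition \ref{peak} and Lemma
\ref{carleson}):
\begin{enumerate}
\item[(i)] if $\psi$ is a local potential of $\omega_T$, there is a holomorphic function $S$ near $y$ such
that $|S|^2e^{-\psi/r^2}$ is uniformly bounded and has a peak of height $1$ and width comparable to
$r$ at $y$;
\item[(ii)] if $\sigma$ is a local holomorphic volume form on $Y$, the nonnegative function
$(\Delta-\partial_t)\log|\pi^*\sigma|^2_{\omega}$ has integral at most $Cr^{2n}$ over
$\pi^{-1}B(y,r)\times[T-4r^2,T-r^2]$.
\end{enumerate}
The first is a partial $C^0$ estimate for the limit. The second says that the fibers bend by a
bounded amount at each scale. It leads to a reverse H\"older inequality between $\omega_Y^m$ and
$\omega_T^m$, and the exponent $p>1$ then comes from the theory of weights \cite{CF}.

Let us compare Theorem \ref{main} with what was known in three situations.
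\begin{enumerate}
\item[(1)] If $\pi$ is birational, the analogue of (a) follows from the elementary bound
$\omega^n\le C\omega_0^n$, as in \cite{ST}. When $m<n$ the corresponding bound would be
$\omega^n\le C(T-t)^{n-m}\omega_0^n$. It is a hypothesis in \cite{Be}, for instance, but it is false in
general.
\item[(2)] If $\pi$ is a projective bundle, Song, Sz\'ekelyhidi and Weinkove \cite{SSW} proved that
$\omega\le C\omega_0$. Hence $F$ is bounded and $d_T$ is uniformly equivalent to the distance of
$\omega_Y$. They asked about more general fibrations. Other locally trivial Fano bundles were
studied in \cite{FZ}, and the blow-up limits for bundles are analyzed in \cite{JS3,JS4}.
\item[(3)] If $X$ is a surface, the singularity is of Type I and the tangent flows are classified
\cite{CCHZ,XZ}. Here $F$ is already unbounded near a singular fiber (Remark \ref{sharp}). So one
cannot take $p=\infty$ in (a), and the uniform equivalence in (2) does not persist.
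\end{enumerate}
For a general fibration it was not known, as far as we are aware, that $\omega_T^m$ is even
absolutely continuous. Song and Tian also predicted that $(Y,d_T)$ is the metric completion of
$\omega_T$. We do not prove this; see Remark \ref{open}.

Section \ref{prelim} collects consequences of the scalar curvature bound. We prove (i) in Section
\ref{holo} and (ii) in Section \ref{estimates}, and finish the proof of Theorem \ref{main} in Section
\ref{proof}.

\section{Preliminary estimates}\label{prelim}

Throughout we put $\tau=T-t$, $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$, $\Box=\partial_t-\Delta$ and
$R=\tr_\omega\Ric$. We let $d^c=\frac{\sqrt{-1}}{2}(\dbar-\partial)$, so that $dd^c=\sqrt{-1}\partial\dbar$.
Functions and forms on $Y$ are identified with their pullbacks to $X$. The letters $c,C,N$ denote
positive constants independent of time, point and scale, which may change between lines, and
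$A\approx B$ means $cB\le A\le CB$. Our starting point is the theorem of Jian and Song \cite{JS1}:
\begin{equation}\label{typeI}
-C\le R\le C/\tau .
\end{equation}
Since $\partial_t\omega^n=-R\omega^n$, we have $\omega(t)^n\le C\omega(s)^n$ for $s\le t$, and the two volume
forms are comparable if $T-s\approx T-t$.

Let $V\subset Y$ be a connected open set which is a closed analytic subset of a Euclidean ball, and on
which $\omega_Y=dd^c\phi_V$. Fix open sets $V''\Subset V'\Subset V$. Finitely many sets like $V''$ cover $Y$.
An estimate stated on $V'$ also holds on a slightly larger set, since $V'$ is arbitrary.

Put $\hat\omega_t=(\tau\omega_0+t\omega_Y)/T$ and choose a volume form $\Omega_0$ with
$dd^c\log\Omega_0=(\omega_Y-\omega_0)/T$. Then $\omega=\hat\omega_t+dd^c\varphi$, where
$\dot\varphi=\log(\omega^n/\Omega_0)$ and $\varphi(0)=0$. Define
\[ u=\varphi+\tau\dot\varphi-n\tau,\qquad U=\phi_V+u\quad\text{on }\pi^{-1}V. \]
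Differentiating the equation for $\varphi$ gives
\begin{equation}\label{U}
dd^cU=\omega-\tau\Ric,\qquad \partial_tU=n-\tau R,\qquad \Box U=0 .
\end{equation}
By \eqref{typeI}, $u$ converges uniformly to a function $u_T$, and with $\psi=\phi_V+u_T$ and
$\Lambda=\log(2T/\tau)$ we have
\begin{equation}\label{Upsi}
|U-\psi|\le C\tau,\qquad |\dot\varphi|\le C\Lambda,\qquad |\varphi-u_T|\le C\tau\Lambda .
\end{equation}
Thus $\psi$ is continuous and plurisubharmonic. It is therefore constant on the fibers and descends to
$V$. We set $\omega_T=dd^c\psi$ and $\mu=\omega_T^m$.

\begin{lemma}\label{basic}
We have $c\,\omega_Y\le\omega\le C\tau^{-N}\omega_0$, and $u_T$ is H\"older continuous on $X$. The measures
$\tau^{m-n}\pi_*\omega^n$ converge weakly to a positive multiple of $\mu$.
\end{lemma}
\begin{proof}
The lower bound is the usual parabolic Schwarz lemma. Indeed
$\Box\log\tr_\omega\omega_Y\le C\tr_\omega\omega_Y$ and $\Box u=\tr_\omega\omega_Y$, so the maximum principle applies to
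$\log\tr_\omega\omega_Y-Au$ for large $A$.

For the upper bound, fix $t_1<T$ and let $t_2=(t_1+T)/2$. On $[0,t_1]$ consider
\[ \Phi=\frac{\varphi(t)-(t/t_2)\varphi(t_2)}{t_2-t}. \]
By \eqref{Upsi}, $|\Phi|\le C\Lambda$ and $|\partial_t\Phi|\le C\Lambda/\tau$. Moreover
$(t_2-t)dd^c\Phi=\omega-(t/t_2)\omega(t_2)-(1-t/t_2)\omega_0$. Hence for large $A$,
\[ \Box(\log\tr_\omega\omega_0-A\Phi)\le-\tr_\omega\omega_0+C\Lambda/\tau . \]
The maximum principle gives $\tr_\omega\omega_0\le C\tau^{-N}$ at time $t_1$. Since $\omega^n\le C\omega_0^n$, the
upper bound follows. In particular $\varphi(t)$ is $C\tau^{-N}$-Lipschitz for $\omega_0$, and then
\eqref{Upsi} shows that $u_T$ is H\"older continuous.

Finally let $\tilde\omega=(t\omega_T+\tau\omega_0)/T$, so that $\omega-\tilde\omega=dd^c(\varphi-tu_T/T)$ has a potential
of size $O(\tau\Lambda)$. If $h$ is a smooth function on $Y$, integration by parts gives
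\[ \Big|\int_Xh\,(\omega^n-\tilde\omega^n)\Big|\le C_h\tau\Lambda\,[\omega_Y]\cdot[\omega]^{n-1}\le C_h\Lambda\,\tau^{n-m+1}. \]
As $\omega_T^{m+1}=0$, the leading term of $\tilde\omega^n$ is a multiple of $\tau^{n-m}\omega_T^m\wedge\omega_0^{n-m}$,
which pushes forward to a multiple of $\tau^{n-m}\mu$.
\end{proof}

Write $d_t$, $B_t$ and $\vol_t$ for the distance, balls and volume of $\omega(t)$. Let $K(x,t;x',s)$ be
the heat kernel of $\Box$, and $\nu_{x,t;s}=K(x,t;\cdot,s)\,\omega(s)^n$ the conjugate heat kernel
measures. The second inequality in (c) below is a scale-invariant form of the diameter bounds of
\cite{JS2}. Its proof follows an idea of Y. Li \cite{Li}; see also \cite{LZ}.

\begin{lemma}\label{heat}
Let $T/2\le s<t<T$ and $\eta=t-s$. Then:
\begin{enumerate}
\item[(a)] $c\,\eta^{-n}e^{-Cd_s(x,x')^2/\eta}\le K(x,t;x',s)\le C\eta^{-n}e^{-c\,d_s(x,x')^2/\eta}$, and
$\int d_s(x,\cdot)^2d\nu_{x,t;s}\le C\eta$;
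\item[(b)] $\vol_sB_s(x,r)\ge cr^{2n}$ and $\vol_sB_s(x,Ar)\le C_Ar^{2n}$ whenever $r^2\le T-s$;
\item[(c)] $d_s-C\sqrt\eta\le d_t\le C(d_s+\sqrt\eta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{typeI} the constant path from $(x,t)$ to $(x,s)$ has bounded reduced length, so
$K(x,t;x,s)\ge c\eta^{-n}$ by \cite{P}. By Bamler \cite[Section 3 and Theorem 7.2]{Ba1} there is a point
$z$ such that the upper bound and the moment bound in (a) hold with $d_s(z,\cdot)$ in place of
$d_s(x,\cdot)$. Comparing these gives $d_s(x,z)\le C\sqrt\eta$, and so both bounds hold as stated. The
$W_1$-distance between $\nu_{x,t;s}$ and $\nu_{x',t;s}$ is at most $d_t(x,x')$ \cite{Ba1}. This yields the
first inequality in (c).

If $\eta\le T-t$, then $R\le C/\eta$ up to time $t$, and the lower bound in (a) is the theorem of
Bamler and Zhang \cite[Theorem 1.4]{BZ}. In general we apply that theorem on $[s,s']$, where
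$s'=(s+t)/2$, and use the semigroup property. This suffices because half of the mass of
$\nu_{x,t;s'}$ lies in $B_{s'}(x,C\sqrt\eta)\subset B_s(x,C'\sqrt\eta)$. In (b), the lower bound is
Perelman's noncollapsing theorem, and the upper bound follows by integrating the lower bound in (a).

It remains to bound $d_t$ from above. We have $\omega(t)=\omega(s)-\eta\Ric(s)+dd^cv$, where
\[ v=\int_s^t\log\frac{\omega(t')^n}{\omega(s)^n}\,dt',\qquad |v|\le C\int_s^t\log\frac{\eta}{t-t'}\,dt'=C\eta . \]
Write $K=K(x,t;\cdot,s)=\eta^{-n}e^{-b}$. Perelman's inequality
$\eta(2\Delta b-|\nabla b|^2+R)+b\le C$, together with $b\ge-C$, gives $\Delta K\ge-CK/\eta$. Hence
$\int\Delta v\,d\nu_{x,t;s}=\int(v-\sup v)\Delta K\,\omega(s)^n\le C$, and so
\[ \int\tr_{\omega(s)}\omega(t)\,d\nu_{x,t;s}\le C . \]
Let $h=d_t(x_0,\cdot)$ and $h_s(x)=\int h\,d\nu_{x,t;s}$. Since $|\nabla h|^2_{\omega(s)}\le\tr_{\omega(s)}\omega(t)$,
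the Poincar\'e inequality of Hein and Naber \cite{HN} shows that $h$ has variance at most $C\eta$ with
respect to $\nu_{x,t;s}$. By (a) and (b), the measures $\nu_{x,t;s}$ and $\nu_{x,t;s'}$ dominate a
common measure of mass $c$. The same is true of $\nu_{x,t;s}$ and $\nu_{x',t;s}$ if
$d_s(x,x')\le\sqrt\eta$. Therefore
\[ |h_s(x)-h_{s'}(x)|+|h_s(x)-h_s(x')|\le C\sqrt\eta . \]
Summing the first term over dyadic scales gives $|h-h_s|\le C\sqrt\eta$. Thus
$d_t(x,x')\le C\sqrt\eta$ whenever $d_s(x,x')\le\sqrt\eta$. Subdividing a geodesic gives the general case.
\end{proof}

By (c), the distances $d_t$ converge uniformly on $X\times X$ to a continuous pseudo-distance $d_T$, and
\begin{equation}\label{dT}
d_s-C\sqrt{T-s}\le d_T\le C\big(d_s+\sqrt{T-s}\big).
\end{equation}
By Lemma \ref{basic}, $d_T$ dominates a multiple of the $\omega_Y$-distance between the images in $Y$.
Write $B_T(x,r)\subset X$ for its balls. From \eqref{dT} and (b),
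\begin{equation}\label{vol}
\vol_tB_T(x,r)\approx r^{2n}\qquad\text{if }T-t\approx r^2 .
\end{equation}
The general fiber has volume proportional to $\tau^{n-m}$. So for a holomorphic $m$-form $\sigma$ from
the base and a Borel set $E$, integration along the fibers gives
\begin{equation}\label{fiber}
\int_{\pi^{-1}E}|\sigma|^2_\omega\,\omega^n=c_0\,\tau^{n-m}\int_E\sqrt{-1}^{\,m^2}\sigma\wedge\bar\sigma ,
\end{equation}
with a fixed constant $c_0>0$. We also need a mean value inequality.

\begin{lemma}\label{moser}
Let $W'\subset W\subset Y$ be open, with $W'$ at $\omega_Y$-distance at least $\delta$ from $Y\setminus W$. If $v\ge0$
and $\Box v\le Av/\eta$ on $\pi^{-1}W\times[t-\eta,t]$, then
\[ \sup_{\pi^{-1}W'}v(\cdot,t)\le C_A\min(\eta,\delta^2)^{-n-1}\int_{t-\eta}^t\int_{\pi^{-1}W}v\,\omega^n\,dt' . \]
\end{lemma}
\begin{proof}
This is Moser iteration with the uniform Sobolev inequality
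$\|v\|_{2n/(n-1)}^2\le C\int(|\nabla v|^2+(R+C)v^2)\omega^n$ of \cite{Ye,Zh}. The term involving $R$ is
supplied by $\partial_t\omega^n=-R\omega^n$. We use cut-off functions pulled back from $Y$, whose gradients
are controlled uniformly in $t$ because $\omega\ge c\,\omega_Y$.
\end{proof}

\section{Holomorphic functions on the base}\label{holo}

Since $Y$ is normal and the fibers are connected, holomorphic functions on $\pi^{-1}V$ and on $V$
are the same thing. Given such a function $S$ and a small $r>0$, write $DS=\partial S-r^{-2}S\,\partial U$. The
next lemma gives a gradient estimate, although we have no pointwise bound on the Ricci curvature.

\begin{lemma}\label{grad}
Let $\rho=|S|^2e^{-U/r^2}$ and $H=|DS|_\omega^2e^{-U/r^2}$. On $\pi^{-1}V'\times[T-r^2,T)$,
\[ \rho+r^2H\le Cr^{-2n}\int_{\pi^{-1}V}\rho\,\omega^n\Big|_{t=T-r^2}. \]
\end{lemma}
\begin{proof}
We work on the time interval $[T-2r^2,T)$. Let $I$ be the integral on the right. By \eqref{Upsi} the
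same integral at any other time is at most $CI$. Away from the zeros of $S$, the function $q=\log\rho$
satisfies $\Box q=0$ and $dd^cq=-\Theta$, where $\Theta=r^{-2}(\omega-\tau\Ric)$. Hence $\Box\rho=-H$, and Lemma
\ref{moser} bounds $\rho$. Integrating $\Box\rho=-H$ against a cut-off function from $Y$ also shows that
$\iint H\omega^ndt\le CI$ over any relatively compact part of $\pi^{-1}V$.

Since $H=e^q|\nabla q|^2$, the Bochner formula gives
\[ \Box H\le-e^q\big(|\nabla\nabla q+\partial q\otimes\partial q|^2+|\Theta|^2\big)+2|\Theta|H . \]
Also $|\nabla H|\le H^{1/2}e^{q/2}(|\nabla\nabla q+\partial q\otimes\partial q|+|\Theta|)$. Therefore
$\Box H\le-|\nabla H|^2/(2H)+2|\Theta|H$ where $H>0$. To absorb the last term let
$\Psi=Ar^2+\tau^2R-n\tau$, with $A$ so large that $\Psi\approx r^2$. From $\Box R=|\Ric|^2$ we get
$\Box\Psi=r^4|\Theta|^2$. Then
\begin{align*}
\Box\frac H\Psi&\le\frac{\Box H}{\Psi}-\frac{H\Box\Psi}{\Psi^2}+\frac{2|\nabla H||\nabla\Psi|}{\Psi^2}
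-\frac{2H|\nabla\Psi|^2}{\Psi^3}\\
&\le\frac H\Psi\Big(2|\Theta|-\frac{r^4|\Theta|^2}{\Psi}\Big)\le\frac{C}{r^2}\frac H\Psi .
\end{align*}
The final inequality also holds at zeros of $H$, which are minima, and at zeros of $S$ by continuity.
Now apply Lemma \ref{moser} to $H/\Psi$.
\end{proof}

Next we show that at a suitable scale the heat kernel is close to $|S|^2e^{-U/r^2}$ for some $S$.
We use the method of Donaldson and Sun \cite{DS}, with a shrinking soliton in place of a tangent
cone. Passing to a smaller scale takes the place of raising the line bundle to a power. Related
constructions on blow-up limits can be found in \cite{HZ}.

\begin{lemma}\label{approx}
For each $\ve>0$ there is $k_0$ with the following property. Given $x\in\pi^{-1}V'$ and
$0<r_1\le1/k_0$, there are an integer $k\le k_0$, a holomorphic function $S$ on $V$, and a time
$t_0\in[T-r^2/2,T)$, where $r=r_1/\sqrt k$, such that at time $T-r^2$,
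\[ \int_{\pi^{-1}V}\Big(|S|e^{-U/2r^2}-K(x,t_0;\cdot,T-r^2)^{1/2}\Big)^2\omega^n\le\ve^2 . \]
\end{lemma}
\begin{proof}
Otherwise there are points $x_i$ and scales $r_i\to0$ for which no $k\le i$ works. Choose
$t_i\in(T-r_i^2/i^2,T)$. The pointed Nash entropy based at $(x_i,t_i)$ is monotone and uniformly
bounded \cite{Ba1}. By the pigeonhole principle there are integers $j_i\le\sqrt i$ and $A_i\to\infty$
such that its oscillation on $[A_i^{-1}r_i^2/j_i,\,A_ir_i^2/j_i]$ tends to zero. Rescale $\omega$, $\tau$ and
$U$ by $j_i/r_i^2$. Then \eqref{U} is unchanged and $T-t_i\to0$. Write
$K_i=K(x_i,t_i;\cdot,\cdot)=\tau^{-n}e^{-b_i}$.

We now use the following results of Bamler \cite{Ba2}, \cite[Theorems 2.4, 2.5, 2.18]{Ba3}. A
subsequence of the flows converges to a metric soliton. The metrics and heat kernels converge
smoothly on its regular part, which has full measure and is the self-similar flow on
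$M\times\{\tau>0\}$ of a gradient shrinking soliton $(M,g,b)$, possibly incomplete. The limit
measure $\nu$ on $M$ is independent of $\tau$. The singular set has Minkowski codimension at least
four, so we can fix $\chi\in C_c^\infty(M)$, $0\le\chi\le1$, for which
$\int(|\nabla\chi|^2+(1-\chi)^2)d\nu$ is much smaller than $\ve^2$.

Let $W\subset M$ be a compact domain with smooth boundary containing the support of $\chi$. We
identify compact subsets of $W\times\{\tau>0\}$ with subsets of the $i$th flow using the convergence.
They lie in $\pi^{-1}V$ for large $i$, by Lemma \ref{heat}(a) and Lemma \ref{basic}. Consider
\[ \gamma_i=d^c(U-\tau b_i) \]
as a one-form on spacetime. By \eqref{U}, its exterior derivative is
\[ (\omega-\tau\Ric-\tau\,dd^cb_i)-dt\wedge d^c\big(\tau R+\partial_t(\tau b_i)\big). \]
The first term tends to zero smoothly, by the soliton equation. So does the second. Indeed, on
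the soliton $\partial_tb=|\nabla b|^2$ and $\tau(R+|\nabla b|^2)-b$ is constant, so
$\tau R+\partial_t(\tau b)$ is constant.

Choose loops forming a basis of $H_1(W;\mathbb{Z})$ modulo torsion. By Stokes' theorem, the periods of
$\gamma_i$ over these loops on the slices $\tau=1$ and $\tau=1/k$ differ by $o(1)$, for each fixed $k$.
Let $\ve'>0$. By Dirichlet's approximation theorem there is an integer $k$, bounded in terms of $W$
and $\ve'$, such that all periods of $k\gamma_i$ at $\tau=1$ lie within $\ve'$ of $2\pi\mathbb{Z}$. After passing to
a subsequence, $k$ is independent of $i$. On the slice $\tau=1/k$ the form $k\gamma_i$ is then almost
closed and has almost integral periods. So for large $i$ there is a smooth map
$\vartheta:W\to\mathbb{R}/2\pi\mathbb{Z}$ with $|d\vartheta-k\gamma_i|_g\le C_W\ve'$. On this slice put
\[ \tilde S=\chi\,K_i^{1/2}\exp\big(U/2\tau+\sqrt{-1}\,\vartheta\big). \]
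Since $k\gamma_i=d^c(U/\tau+\log K_i)$, we have
\[ \dbar\tilde S=\big(\dbar\chi+\sqrt{-1}\,\chi\,(d\vartheta-k\gamma_i)^{0,1}\big)K_i^{1/2}e^{U/2\tau+\sqrt{-1}\vartheta}. \]
As $\omega/\tau$ converges to $g$, taking $\ve'$ small and $i$ large gives
\[ \tau\int|\dbar\tilde S|^2e^{-U/\tau}\omega^n\le\frac{\ve^2}{4},\qquad
\int\big(|\tilde S|e^{-U/2\tau}-K_i^{1/2}\big)^2\omega^n\le\frac{\ve^2}{4}. \]

The K\"ahler manifold $\pi^{-1}V$ is weakly pseudoconvex, and $\Ric+dd^c(U/\tau)=\omega/\tau$. By
H\"ormander's estimate \cite{De} we can solve $\dbar\xi=\dbar\tilde S$ with
$\int|\xi|^2e^{-U/\tau}\omega^n\le\ve^2/4$. Then $S=\tilde S-\xi$ satisfies the conclusion with the integer
$j_ik$. Since $j_ik\le i$ for large $i$, this is a contradiction.
\end{proof}

We can now prove the estimate (i).

\begin{proposition}\label{peak}
For every $x\in\pi^{-1}V'$ and every sufficiently small $r$, there is a holomorphic function $S$ on
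$V$ such that $\rho=|S|^2e^{-\psi/r^2}$ has the following properties on $\pi^{-1}V'$:
\begin{enumerate}
\item[(a)] $\rho(x)=1$, $\rho\le C$, and $\rho\le1/2$ outside $B_T(x,Cr)$;
\item[(b)] $|DS|^2_{\omega(t)}e^{-\psi/r^2}\le Cr^{-2}$ for all $t\ge T-r^2$, and $\sqrt\rho$ is $C/r$-Lipschitz for
$d_T$.
\end{enumerate}
\end{proposition}
\begin{proof}
First let $r$ and $S$ be given by Lemma \ref{approx}, and work at time $T-r^2$. By Lemma \ref{grad}, the
function $\phi=r^n|S|e^{-U/2r^2}$ is bounded by $C$ and is $C/r$-Lipschitz, with $C$ independent of
$\ve\le1$. Its $L^2$ distance from $r^nK^{1/2}$ is at most $\ve r^n$. By Lemma \ref{heat}(a),
$r^nK^{1/2}$ is at least $c$ on $B_{T-r^2}(x,r)$ and at most $Ce^{-cA^2}$ outside $B_{T-r^2}(x,Ar)$.

Using the Lipschitz bound and Lemma \ref{heat}(b), we conclude that $\phi(x)\ge c/2$ for small $\ve$. In
the same way, $\phi$ is below any prescribed positive number outside $B_{T-r^2}(x,Ar)$, if $A$ is
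large and $\ve$ is small. Fix such $A$ and $\ve$. In view of \eqref{Upsi} and \eqref{dT}, a multiple of
$S$ satisfies (a). Lemma \ref{grad} gives the first part of (b). It also shows that
$|S|e^{-U/2r^2}$ is $C/r$-Lipschitz for $d_t$, and letting $t\to T$ gives the second part.

For an arbitrary small $r$, apply the above with $r_1^2=k_0!\,r^2$. This gives a function $S$ at the
scale $(k_0!/k)^{1/2}r$. Its power $S^{k_0!/k}$ has the required properties at scale $r$.
\end{proof}

Since $\rho$ is constant on the fibers, (a) shows that they have $d_T$-diameter zero. So $d_T$ is a
distance on $Y$ inducing its topology, which recovers the Gromov-Hausdorff convergence of \cite{JS2},
and $B_T(x,r)=\pi^{-1}B(\pi(x),r)$.

The next lemma uses the peak functions to build a holomorphic $m$-form which is nondegenerate at a
given scale.

\begin{lemma}\label{wronskian}
Let $y\in V''$ and let $r$ be small. Then $\mu(B(y,r))\approx r^{2m}$. Moreover there is a holomorphic
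$m$-form $\Sigma$, pulled back from $V$, such that
\[ q=\log\big(r^{2m}|\Sigma|_\omega^2\big)-\frac{m+1}{4r^2}\,U \]
satisfies $q\le C$ on $\pi^{-1}V'\times[T-4r^2,T)$, and $q(x',T-r^2/2)\ge-C$ for some
$x'\in\pi^{-1}B(y,Cr)$.
\end{lemma}
\begin{proof}
Let $j$ be a large integer. Let $S_0$, $\rho_0$ be given by Proposition \ref{peak} at $y$ and scale
$2\sqrt j\,r$, and put $\Omega=V'\cap\{\rho_0>2/3\}$. Then $\Omega\subset B(y,C\sqrt j\,r)\Subset V'$. Choose a
maximal $cr$-separated subset of $\overline\Omega$, and let $S_i$, $\rho_i$ be peak functions at its points
at scale $2r$. If $c$ is small then $\max_{i\ge1}\rho_i\ge1/2$ on $\overline\Omega$. By \eqref{vol} and the
almost monotonicity of $\omega^n$, there are at most $Cj^n$ such points. Define a holomorphic map $\zeta$
near $\overline\Omega$ with components $\zeta_i=S_i/S_0^j$. Then
\begin{equation}\label{zeta}
\tfrac12\rho_0^{-j}\le|\zeta|^2\le Cj^n\rho_0^{-j}\quad\text{on }\overline\Omega ,
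\end{equation}
with $C$ independent of $j$. Put $G=-\log\rho_0$, $\tilde G=j^{-1}\log|\zeta|^2$ and $L=\log(3/2)$. Since
$\rho_0(y)=1$ and $\rho_0=2/3$ on $\partial\Omega$, we can fix $j$ so large that
\[ |\tilde G-G|<L/8\ \text{ on }\overline\Omega,\qquad |\zeta-\zeta(y)|\ge1\ \text{ on }\partial\Omega . \]
From now on constants may depend on $j$. In the quotient rule for $d\zeta_i$ the terms involving
$\partial U$ cancel, so Proposition \ref{peak}(b) gives
\begin{equation}\label{dzeta}
r^2dd^c|\zeta|^2\le C\omega(t)\quad\text{on }\pi^{-1}\Omega,\text{ for }t\ge T-4r^2 .
\end{equation}

We claim that
\begin{equation}\label{mass}
\int_\Omega(dd^c|\zeta|^2)^m\approx1 .
\end{equation}
The upper bound follows from \eqref{dzeta}, \eqref{fiber} and \eqref{vol}. For the lower bound, note that
$\zeta$ maps $\Omega\cap\{|\zeta-\zeta(y)|<1\}$ properly to the unit ball centered at $\zeta(y)$. Its fibers are
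compact analytic subsets of $V$, hence finite. So the image is an $m$-dimensional analytic set
through the center, and its volume is bounded below by Lelong's theorem.

Letting $t\to T$ in \eqref{dzeta} gives $r^2dd^c|\zeta|^2\le C\omega_T$ on $\Omega$. Hence
$\mu(B(y,Cr))\ge cr^{2m}$. For the opposite bound, observe that $G$ and $\tilde G$ are continuous and
plurisubharmonic, with $4jr^2dd^cG=\omega_T$. The set $\Omega'=\{\tilde G<G/2+L/4\}$ is relatively compact
in $\Omega$, and it contains $\{G<L/4\}\supset B(y,cr)$. The comparison principle, applied on a
resolution, and \eqref{zeta} give
\[ r^{-2m}\mu(B(y,cr))\le C\int_{\Omega'}(dd^c\tilde G)^m\le C\int_\Omega(dd^c|\zeta|^2)^m\le C . \]
As $r$ is arbitrary, $\mu(B(y,r))\approx r^{2m}$.

By \eqref{mass} we can order the components so that $\sigma=d\zeta_1\wedge\dots\wedge d\zeta_m$ satisfies
$\int_\Omega\sqrt{-1}^{\,m^2}\sigma\wedge\bar\sigma\ge c$. Put $h_0=S_0^j$ and $h_l=S_l$ for $1\le l\le m$, and let
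\[ \Sigma=h_0^{m+1}\sigma=\sum_{l=0}^m(-1)^lh_l\,dh_0\wedge\dots\wedge\widehat{dh_l}\wedge\dots\wedge dh_m . \]
This form is holomorphic on all of $\pi^{-1}V$. It does not change if each $dh_l$ is replaced by
$dh_l-h_l\,\partial U/4r^2$, so Proposition \ref{peak} gives $q\le C$. By \eqref{fiber} and \eqref{vol}, at time
$T-r^2/2$ there is a point $x'\in\pi^{-1}\Omega$ where $|\sigma|^2_\omega\ge cr^{-2m}$. Since $\rho_0>2/3$ there,
$q\ge-C$ at this point.
\end{proof}

\section{The main estimates}\label{estimates}

If $\sigma$ is any holomorphic form on an open subset of $X$, then $\Box|\sigma|^2=-|\nabla\sigma|^2$. Hence
$\Box\log|\sigma|^2\le0$ where $\sigma\ne0$. Let $X^\circ$ be the set of points at which $\pi$ is a submersion to
the smooth locus of $Y$. On $X^\circ\times[0,T)$ define
\[ a=-\Box\log|\sigma|^2_\omega\ge0 , \]
where $\sigma$ is a nowhere vanishing local holomorphic $m$-form on $Y$. Two such forms differ by a
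holomorphic factor, so \emph{$a$ does not depend on $\sigma$}. This allows us to estimate $a$ with a form
adapted to each scale, and then to apply the result to one fixed form. We extend $a$ by zero. Here
is the estimate (ii).

\begin{lemma}\label{carleson}
For all $y\in Y$ and all small $r$,
\[ \int_{T-4r^2}^{T-r^2}\int_{\pi^{-1}B(y,r)}a\,\omega^n\,dt\le Cr^{2n}. \]
\end{lemma}
\begin{proof}
We may assume that $y\in V''$. Let $0\le a'\le a$ be smooth and compactly supported in
$(X^\circ\cap\pi^{-1}B(y,r))\times(T-4r^2,T-r^2)$, and write its integral as $Ir^{2n}$. It is enough to
bound $I$. Solve $\Box\Phi=a'$ on $X$ with $\Phi=0$ at time $T-4r^2$, and take $q$ and $x'$ from Lemma
\ref{wronskian}.

Where $\Sigma\ne0$ we have $\Box q\le0$, and $\Box q=-a$ on $X^\circ$. At zeros of $\Sigma$ we have $q=-\infty$. So
the maximum principle applies to $q+\Phi$ on $\pi^{-1}V'\times[T-4r^2,T-r^2/2]$. The boundary of
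$\pi^{-1}V'$ is at distance at least $c$ from the support of $a'$, so $\Phi\le CIe^{-c/r^2}$ there by Lemma
\ref{heat}(a). On the other hand, the lower bound in that lemma and \eqref{dT} give
$\Phi(x',T-r^2/2)\ge cI$. Therefore
\[ cI-C\le(q+\Phi)(x',T-r^2/2)\le C+CIe^{-c/r^2}, \]
and $I\le C$ if $r$ is small.
\end{proof}

Now choose coordinates in the ball containing $V$ such that $\sigma=dz_1\wedge\dots\wedge dz_m$ does not vanish
identically on $V$. Put
\[ \lambda=\sqrt{-1}^{\,m^2}\sigma\wedge\bar\sigma,\qquad w=|\sigma|^2_\omega . \]
The image under $\pi$ of the zero set of $w$ is a proper analytic subset of $V$, by the theorems of
Remmert and Sard. Choose a holomorphic function $f\not\equiv0$ on $V$ which vanishes on this set and on
the singular locus, with $|f|\le1/2$ on $V'$. Then $\pi^{-1}\{f\neq0\}\subset X^\circ$. By Lemma \ref{basic} and
the Nullstellensatz,
\begin{equation}\label{w}
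c\,\tau^N|f|^N\le w\le C\quad\text{on }\pi^{-1}V'.
\end{equation}
Since $\lambda\le C\omega_Y^m\le C\mu$ on $V'$, we can write $\lambda=\kappa\mu$ with $\kappa$ bounded. Our goal is to show
that $\kappa$ is rarely small. The key is the following reverse H\"older inequality.

\begin{lemma}\label{reverse}
There is a constant $N_1$ such that if $y\in V''$ and $0<r\le|f(y)|^{N_1}$, then
\[ \esup_{B(y,2r)}\kappa\le C\,\frac{\lambda(B(y,r))}{\mu(B(y,r))}. \]
\end{lemma}
\begin{proof}
Put $\delta=|f(y)|$, $r_j=2^{-j}$ and $t_j=T-r_j^2$. Fix $j_0$ so that the preceding lemmas apply at all
scales up to $r_{j_0}$. Let $0\le\chi\le1$ be a smooth function with compact support in
$V\cap\{f\ne0\}$, equal to $1$ on $W=V'\cap\{|f|>\delta/8\}$. For $j\ge j_0$ let $\Phi_j\ge0$ be the solution on $X$
of
\[ \Box\Phi_j=\chi\,a\,\mathbf{1}_{[t_j,t_{j+1}]},\qquad \Phi_j=0\ \text{ for }t\le t_j . \]
Then $\ell=\log w+\sum_j\Phi_j$ satisfies $\Box\ell=0$ on $\pi^{-1}W\times[t_{j_0},T)$. We will show that $\ell$, and
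the terms $\Phi_j$ coming from scales larger than $r$, are nearly constant at scale $r$. For this we use
the following observation. If $v$ is a function on $X\times[T-r^2,T)$ with $|\nabla v|\le L$ at time $T-r^2$
and $|\Box v|\le L/r$, then
\begin{equation}\label{osc}
\operatorname{osc}v\le CLr\quad\text{on }\pi^{-1}B(y,r)\times[T-r^2,T).
\end{equation}
This follows from Duhamel's formula, the moment bound in Lemma \ref{heat}(a), and \eqref{dT}.

We first estimate $\Phi_j$. By Lemma \ref{wronskian}, any ball of radius $Ar_j$ in $Y$, with $A\ge1$, is
covered by $CA^{2m}$ balls of radius $r_{j+1}$. Apply Lemma \ref{carleson} on each of them, and use the
Gaussian upper bound and \eqref{dT}. This gives $\Phi_j\le C$ at time $t_{j+2}$. Applying the maximum
principle to $\Phi_j$ and to $(t-t_{j+2})|\nabla\Phi_j|^2+\Phi_j^2$, we obtain
\begin{equation}\label{Phi}
\Phi_j\le C\ \text{ for }t\ge t_{j+2},\qquad |\nabla\Phi_j|\le C/r_j\ \text{ for }t\ge t_{j+3}.
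\end{equation}
Covering all of $Y$ in the same way, and using $R\ge-C$, we also get
$\int_X\Phi_j\,\omega^n\le Cr_j^{2n-2m}$ at all times.

Next we estimate $\ell$. The last bound is summable in $j$. Together with \eqref{w} and
$\omega^n\le C\omega_0^n$, it shows that $|\ell|$ has spacetime integral at most $C$ over
$\pi^{-1}W\times[t_{j_0},T)$. Lemma \ref{moser} then gives $|\ell|\le C\delta^{-N}$ for $t\ge t_{j_0+1}$, over the
part of a slightly smaller $V'$ where $|f|>\delta/4$. We have $\Box\ell^2=-2|\nabla\ell|^2$ and $\Box|\nabla\ell|^2\le0$.
Integrating the first identity against a cut-off function and applying Lemma \ref{moser} again, we
get $|\nabla\ell|\le C\delta^{-N}$ for $t\ge t_{j_0+2}$ over the $c\delta$-neighborhood of $y$ with respect to $\omega_Y$.
Multiplying $\ell$ by a cut-off function supported in this neighborhood, we can apply \eqref{osc} with
$L=C\delta^{-N}$.

Choose $i$ with $r_i\le r<2r_i$, and let $P=\pi^{-1}B(y,r_{i-2})\times[t_{i-2},T)$. If $N_1$ is large, the
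oscillation of $\ell$ on $P$ is at most $1$. By \eqref{osc} and \eqref{Phi}, the oscillation of $\Phi_j$ on $P$
is at most $Cr_i/r_j$ for $j\le i-5$, and these bounds have bounded sum. So there is a number $L_0$
such that
\begin{equation}\label{decomp}
\Big|\log w+\sum_{j\ge i-4}\Phi_j-L_0\Big|\le C\quad\text{on }P .
\end{equation}

In particular $w\le Ce^{L_0}$ on $P$. Let $B(y',r')\subset B(y,2r)$ with $r'\le r$. Applying \eqref{fiber} and
\eqref{vol} at time $T-r'^2$, we find
\[ \lambda(B(y',r'))\le Ce^{L_0}r'^{2m}\le Ce^{L_0}\mu(B(y',r')). \]
By Vitali's covering lemma, $\kappa\le Ce^{L_0}$ almost everywhere on $B(y,2r)$.

At time $t_i$ the sum in \eqref{decomp} has only the four terms $i-4\le j\le i-1$. For each of them and
for $x\in\pi^{-1}(y)$, \eqref{Phi} gives
\[ \int\Phi_j(\cdot,t_i)\,d\nu_{x,t_{i+1};t_i}=\Phi_j(x,t_{i+1})\le C . \]
By the Gaussian lower bound, the average of $\Phi_j(\cdot,t_i)$ over $\pi^{-1}B(y,r_i)$ is bounded. So the
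average of $\log w$ is at least $L_0-C$. Jensen's inequality, \eqref{fiber} and \eqref{vol} now give
$\lambda(B(y,r_i))\ge ce^{L_0}r_i^{2m}$. Since $\mu(B(y,r))\approx r_i^{2m}$, this proves the lemma.
\end{proof}

\section{The limit on the base}\label{proof}

We now deduce Theorem \ref{main}. The first step is a version of the stopping time argument
for $A_\infty$ weights \cite{CF}, carried out away from the zero set of $f$.

\begin{lemma}\label{integrable}
For each compact $Y_0\subset V''$ there is $\ve>0$ such that $\int_{Y_0}\kappa^{-\ve}d\mu<\infty$.
\end{lemma}
\begin{proof}
By Lemma \ref{wronskian}, $(Y,d_T,\mu)$ is Ahlfors regular. So it carries a system of dyadic cubes
\cite{Ch}. These are nested partitions $\mathcal{Q}_j$ of $Y$, up to null sets, such that each
$Q\in\mathcal{Q}_j$ lies between two concentric balls of radii $c\theta^j$ and $C\theta^j$, for a fixed
$\theta\in(0,1)$. Put $\kappa_Q=\lambda(Q)/\mu(Q)$.

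Let $\delta$ be small, and choose $J$ with $\theta^J\approx\delta^{N_1+1}$. Let $Q_0\in\mathcal{Q}_J$ meet
$Y_0\cap\{|f|>2\delta\}$. Then $Q_0\subset V''\cap\{|f|>\delta\}$, since $f$ is Lipschitz for $d_T$. By \eqref{w},
\eqref{fiber} and \eqref{vol} we have $\kappa_{Q_0}\ge\delta^{N_2}$ for some fixed $N_2$. Iterating Lemma
\ref{reverse} a bounded number of times, we find a constant $A\ge1$, independent of $\delta$, such that
\[ \esup_Q\kappa\le A\kappa_{Q'} \]
whenever $Q\subset Q_0$ is a cube and $Q'$ is $Q$ or one of its children.

Given a cube $Q\subset Q_0$, consider the maximal cubes $Q'\subset Q$ with $\kappa_{Q'}<\kappa_Q/2$, and let $E$ be
their union. Then
\[ \kappa_Q\,\mu(Q)\le\tfrac12\kappa_Q\,\mu(Q)+A\kappa_Q\,\mu(Q\setminus E), \]
so $\mu(E)\le(1-1/2A)\mu(Q)$. By maximality, $\kappa_{Q'}\ge\kappa_Q/2A$ for each of these cubes. By the martingale
convergence theorem, $\kappa\ge\kappa_Q/2$ almost everywhere on $Q\setminus E$. Repeating the construction inside
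each $Q'$, we obtain for every $k\ge1$
\[ \mu\big(Q_0\cap\{\kappa<(2A)^{-k}\kappa_{Q_0}\}\big)\le(1-1/2A)^k\mu(Q_0). \]
Take $k=\lceil\log(1/\delta)\rceil$ and sum over the cubes $Q_0$. For some $N_3$ and $\alpha>0$ this gives
\[ \mu\big(Y_0\cap\{\kappa<\delta^{N_3}\}\big)\le C\delta^\alpha+\mu\big(Y_0\cap\{|f|\le2\delta\}\big). \]

For the last term we use a theorem of Dinh, Nguy\^en and Sibony \cite{DNS}. It states that a wedge
product of currents with H\"older continuous plurisubharmonic potentials is locally moderate. This
means that, with respect to its trace measure, $e^{-\alpha'v}$ is locally integrable for every
plurisubharmonic $v$, for some $\alpha'>0$ depending on $v$ and on the compact set. By Lemma \ref{basic}
this applies to $\omega_T^m\wedge\omega_0^{n-m}$ on $X$, which pushes forward to a multiple of $\mu$. Taking
$v=\log|f|$, we get $\mu(Y_0\cap\{|f|\le2\delta\})\le C\delta^{\alpha'}$. Thus the measure of $Y_0\cap\{\kappa<\delta^{N_3}\}$
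decays like a power of $\delta$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\omega_Y^m=\kappa_Y\mu$. Locally $\kappa_Y\ge c\kappa$. Covering $Y$ by finitely many sets $Y_0$, we obtain
$\int_Y\kappa_Y^{-\ve}d\mu<\infty$ for some $\ve>0$. In particular $\kappa_Y>0$ $\mu$-almost everywhere. So
$\mu=F\omega_Y^m$ with $F=1/\kappa_Y$, and
\[ \int_YF^{1+\ve}\omega_Y^m=\int_Y\kappa_Y^{-\ve}\,d\mu<\infty . \]
By Lemma \ref{basic}, $\omega_T\ge c\,\omega_Y$. Hence $\omega_T\wedge\omega_Y^{m-1}\le C\omega_T^m$, which gives
$\omega_T\le CF\omega_Y$ on the smooth locus. This proves (a).

The volume bounds in (b) are contained in Lemma \ref{wronskian}, and the convergence of measures
in Lemma \ref{basic}. The volume bounds imply that $\mu$ is comparable to the $2m$-dimensional Hausdorff
measure of $d_T$, so the Hausdorff dimension is $2m$.

It remains to prove rectifiability. Let $h=d_T(y_0,\cdot)$. This is a uniform limit of distance functions
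$h_t$ of $\omega(t)$, which satisfy $\sqrt{-1}\partial h_t\wedge\dbar h_t\le\omega(t)$. By weak lower semicontinuity,
$h$ lies in $W^{1,2}(X,\omega_0)$ and $\sqrt{-1}\partial h\wedge\dbar h\le\omega_T$. So on a coordinate ball in the set of
regular values of $\pi$ we have $|\nabla h|\le C\sqrt F$. Let $\mathcal{M}$ be the Euclidean maximal function of
$\sqrt F$ on this ball. The usual pointwise inequality for Sobolev functions, applied with $y_0=y$,
gives
\[ d_T(y,y')\le C|y-y'|\big(\mathcal{M}(y)+\mathcal{M}(y')\big) \]
on a smaller ball. So the identity map is Lipschitz from the Euclidean distance to $d_T$ on each set
$\{\mathcal{M}\le k\}$. Countably many such sets cover $Y$ up to a set of zero $\omega_Y^m$-measure. By (a), this set
also has zero $\mu$-measure, and hence zero Hausdorff measure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The base of an extremal contraction of fiber type is $\mathbb{Q}$-factorial and log terminal \cite{Fu}.
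The class $\mathcal{K}_{H,p}(Y)$ is defined using a volume form $\Omega_Y$ which is given locally by a generator of a
multiple of $K_Y$. Powers of holomorphic $m$-forms are holomorphic multiples of this generator, so
$\omega_Y^m=G\,\Omega_Y$ with $G$ bounded. Therefore
\[ \int_Y(\omega_T^m/\Omega_Y)^p\,\Omega_Y=\int_YF^pG^{p-1}\omega_Y^m<\infty . \]
As $\omega_T$ has continuous potentials, $\omega_T/2\pi\in\mathcal{K}_{H,p}(Y)$. Song and Tian \cite{ST} proved that on a
$\mathbb{Q}$-factorial log terminal projective variety, such a current is the initial value of a unique weak
K\"ahler-Ricci flow, which exists as long as $H+tK_Y$ is ample.
\end{proof}

\begin{remark}\label{sharp}
The density $F$ can be unbounded even when $Y$ is a smooth curve. Let $X$ be a ruled surface blown up at
one point, let $\pi$ be the map to the base curve, and let $\omega_0$ satisfy \eqref{class}. Let $z$ be a
coordinate centered at the image $y$ of the singular fiber. By \cite{CCHZ,XZ}, the flow is of Type I and
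its tangent flow along this fiber is the soliton of \cite{BCCD} on the blow-up of $\mathbb{P}^1\times\mathbb{C}$.

Suppose that $F$ is bounded near $y$. Then $\lambda(B(y,r))\ge cr^2$, so by \eqref{fiber} the functions $z/r$
subconverge to a nonconstant holomorphic function on the soliton. On the other hand, $|dz|^2$ is bounded
and $\Box|dz|^2=-|\nabla dz|^2$. After a cut-off, this shows that $|\nabla dz|^2$ is integrable up to time $T$
against the conjugate heat kernel. So the limit function has parallel differential, and the soliton
splits off a factor $\mathbb{C}$. This is impossible, since it contains a $(-1)$-curve. By Theorem
\ref{main}(b), it also follows that $d_T$ is not uniformly equivalent to the distance of $\omega_Y$.
\end{remark}

\begin{remark}\label{open}
Theorem \ref{main} shows that the potential of $\omega_T$ lies in $W^{2,p}_{\rm loc}$ on the smooth locus of $Y$. One
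expects that $\omega_T$ is a smooth K\"ahler metric on a Zariski open set, with metric completion $(Y,d_T)$.
In view of \eqref{decomp}, a first step would be to improve the bound in Lemma \ref{carleson} by a
positive power of $r$ near a general point of $Y$. Our argument does not give this. It would also be
desirable to allow $X$ to have log terminal singularities, since such varieties appear at later stages
of the program. That would require singular versions of \eqref{typeI} and of the heat kernel theory
used above.
\end{remark}

\end{document}
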